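# Hecke fields of the four-punctured line in characteristic 2

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $q$ be a power of $2$. There are $q$ cusp forms on $\mathrm{PGL}_2$ over $\mathbb F_q(t)$ with Steinberg ramification at $0,1,\lambda,\infty$, up to twist. We show that, outside an arbitrarily small proportion of $\lambda\in\mathbb F_q$, all their Hecke fields have degree at least a constant times $q$. The same bound holds for the dimension of any semistable abelian variety which degenerates at these four points only. We also show that at most $8g^3$ values of $\lambda\in\overline{\mathbb F}_2$ admit such an abelian variety of dimension at most $g$.

**Contents.** 1. Introduction. 2. Review: cusp forms on the four-punctured line. 3. Review: Drinfeld modules. 4. Statement of the main result. 5. Proof of the main results.

## 1. Introduction

Let $q$ be a power of a prime $p$, let $\lambda\in\mathbb F_q\setminus\{0,1\}$, and put $S:=\{0,1,\lambda,\infty\}$. Let $\mathcal A(q,\lambda)$ be the set of cuspidal automorphic representations of $\mathrm{PGL}_2$ over $\mathbb F_q(t)$ which are unramified outside $S$, Steinberg at $\infty$, and Steinberg up to an unramified twist at $0,1,\lambda$. It has $q$ elements [Kon09], [DF13, §7]. For $\pi\in\mathcal A(q,\lambda)$, let $\mathbb Q(\pi)$ be the number field generated by the Hecke eigenvalues of $\pi$. The Galois orbit of $\pi$ lies in $\mathcal A(q,\lambda)$ and has $[\mathbb Q(\pi):\mathbb Q]$ elements.

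Kontsevich [Kon09] computed many examples and observed that there are typically four Galois orbits, each of size about $q/4$. This is a function field analogue of Maeda's conjecture (*cf.* [Lam22], [KL22]). We formulate the order of magnitude predicted by his observation as follows.

**Conjecture 1.1.** *Fix $p$. For every $\delta>0$ there is a constant $M$ with the following property. For every power $q$ of $p$ and all but at most $\delta q$ values of $\lambda$, every $\pi\in\mathcal A(q,\lambda)$ satisfies $[\mathbb Q(\pi):\mathbb Q]\geqslant q/M$. In particular, $\mathcal A(q,\lambda)$ has at most $M$ Galois orbits.*

We prove this conjecture for $p=2$ (Theorem 4.1). We do not determine the exact number of orbits or their Galois groups, and the method does not apply to odd $p$.

The earlier results in this direction are finiteness theorems. Lam [Lam22] showed that only finitely many $\lambda\in\overline{\mathbb F}_p$ carry a non-trivial rank two local system pulled back from a fixed quaternionic Shimura variety. Krishnamoorthy and Lam [KL22] showed that only finitely many trace fields of bounded degree occur, provided that they are unramified at $p$. Our argument depends on the opposite behaviour at $p$: the fields $\mathbb Q(\pi)$ are large because they are very wildly ramified at $2$. It also gives a finiteness theorem with an explicit polynomial bound (Theorem 4.2).

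The question has a geometric side. Semistable elliptic surfaces over $\mathbb P^1$ with four singular fibres were classified by Beauville [Bea82], and by Lang [Lan91] in positive characteristic. They exist for very few $\lambda$. For $\lambda\in\overline{\mathbb F}_2\setminus\{0,1\}$, let $g(\lambda)$ be the least dimension of a semistable abelian variety over $\overline{\mathbb F}_2(t)$ whose set of bad places is non-empty and contained in $S$. Drinfeld modular curves give $g(\lambda)\leqslant q$ for $\lambda\in\mathbb F_q$. We show that this is the true order of magnitude for almost all $\lambda$. No endomorphisms are assumed.

The proof has two steps. First, we reduce the multiplication table of the Hecke algebra modulo $4$. This shows that the $2$-adic valuations of the numbers $a_x-1$, where $a_x$ is the Hecke eigenvalue at a rational point $x$, are governed by a Drinfeld module
$$\phi_T(y)=y^2+\Delta y^4,\qquad \Delta=\Delta(\lambda).$$
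Every ramification index of $\mathbb Q(\pi)$ at $2$ is divisible by the size of the submodule generated by one explicit point of the adjoint of $\phi$.

Second, we show that this submodule usually has bounded index in $\mathbb F_q$. This is a problem of the type of Artin's primitive root conjecture. Small prime divisors of the index are treated as in Hooley's work [Hoo67], using Weil's bound. For large primes, the counting argument of Gupta and Murty [GM86] needs many independent points, and we have only one. We obtain the others from isogenous Drinfeld modules, which belong to the same family.

The necessary background is collected in §2 and §3. The results are stated in §4 and proved in §5.

## 2. Review: cusp forms on the four-punctured line

The multiplication table in Proposition 2.3 is due to Kontsevich [Kon09]; see also [dB19]. We derive it in the coordinates of [EFK22], by a computation valid in every characteristic.

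**2.1. Parabolic bundles.** A parabolic bundle is a rank two bundle $\mathcal E$ on $\mathbb P^1_{\mathbb F_q}$ with a line $l_v$ in its fibre at each $v\in S$. The *modification* of $\mathcal E$ along a line in the fibre at a rational point $x$ is the subsheaf $\mathcal E'$ of sections whose value at $x$ lies in that line. When $x\in S$ we modify along $l_x$, and the new line is the kernel of $\mathcal E'|_x\to\mathcal E|_x$.

The new vector of $\pi\in\mathcal A(q,\lambda)$ is a non-zero function $h$ on isomorphism classes of parabolic bundles, invariant under tensoring with line bundles. It has the following standard properties.

* **(N)** The sum of $h$ over the $q+1$ choices of one line $l_v$ is zero.
* **(W)** Modification at $v\in S$ multiplies $h$ by a sign $\eta_v$.
* **(H)** For $x\in\mathbb F_q\setminus S$, the sum of $h$ over the $q+1$ modifications of $\mathcal E$ at $x$ is $a_xh(\mathcal E)$.
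* **(C)** Let $L_1,L_2$ be line bundles and $S=S_1\sqcup S_2$. The parabolic extensions of $L_2$ by $L_1$ with $l_v\subset L_1$ exactly for $v\in S_1$ are classified by $H^1(L_1L_2^{-1}(-S_2))$. The sum of $h$ over this group is zero.

The degrees of $L_1L_2^{-1}(-S_2)$ and $L_2L_1^{-1}(-S_1)$ add up to $-4$. By (C), $h$ vanishes on the split extension unless both degrees are $-2$. If both are $-2$, its value there is $1-q$ times its value on the non-split extension, in either order.

Write $[z_0,z_1,z_\lambda,z_\infty]$ for $\mathcal Oe_1\oplus\mathcal Oe_2$ with $l_v$ spanned by $e_1+z_ve_2$, or by $e_2$ if $z_v=\infty$. Put $h(y):=h([0,1,y,\infty])$ for $y\in\mathbb P^1(\mathbb F_q)$. The preceding paragraph describes $h$ on all bundles of even degree.

1. If three of the $z_v$ agree, then $h([z_0,z_1,z_\lambda,z_\infty])=0$. Otherwise let
$$z=\frac{(z_\lambda-z_0)(z_1-z_\infty)}{(z_1-z_0)(z_\lambda-z_\infty)}.$$
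The value of $h$ is $(1-q)h(z)$ if the $z_v$ form two equal pairs, and $h(z)$ if they do not.
2. On $\mathcal O(n)\oplus\mathcal O(-n)$, the function $h$ vanishes if $n\geqslant2$, or if $n=1$ and some $l_v$ lies in $\mathcal O(1)$.
3. There remain one indecomposable bundle $\mathcal N$ with $n=1$, and its split form, on which $h$ equals $(1-q)h(\mathcal N)$.

**2.2. Symmetries.** Modify $[0,1,y,\infty]$ at $\infty$, and at $x\in\mathbb F_q$ along the line of slope $s\in\mathbb F_q$. After a twist, the result has the basis $e_1+se_2,\ (t-x)e_2$, in which it is
$$\Big[\frac sx,\ \frac{1-s}{1-x},\ \frac{y-s}{\lambda-x},\ 0\Big].\tag{2.2.1}$$
If $x\in S$, the entry at $x$ is to be read as $\infty$. For $s=\infty$ the result is $\mathcal O(-x-\infty)e_1\oplus\mathcal Oe_2$.

Let $\Gamma\cong(\mathbb Z/2)^2$ consist of the identity and
$$\gamma_0(y)=\frac\lambda y,\qquad\gamma_1(y)=\frac{y-\lambda}{y-1},\qquad\gamma_\lambda(y)=\frac{\lambda(y-1)}{y-\lambda}.$$
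Note that $\gamma_v(\infty)=v$. Taking $x=s=0$ and $x=s=1$ in (2.2.1), we see that $h(\gamma y)=\pm h(y)$ for all $\gamma\in\Gamma$.

Taking $x=y=s=\lambda$ gives $h(\infty)=\eta_\lambda\eta_\infty h(\lambda)$. Taking $x=\lambda$ and $y=s=\infty$ gives $h(\mathcal N)=\eta_\lambda\eta_\infty h(\infty)$, since modifications at points of $S$ preserve indecomposability. Hence $h(\mathcal N)=h(\lambda)$.

**Proposition 2.3.** *We have $h(\infty)\ne0$. The numbers $b_y:=h(y)/h(\infty)$ are algebraic integers with the following properties.*

1. *$b_\infty=1$, $\ \sum_yb_y=0$, and $b_{\gamma y}=\pm b_y$ for $\gamma\in\Gamma$.*
2. *$b_x=-\eta_\infty a_x$ for $x\notin S$.*
3. *For $x,y\notin S$ we have*
$$b_xb_y=-\sum_{s\in\mathbb P^1(\mathbb F_q)}b_{z(s)}+q\sum_{\gamma\in\Gamma,\ \gamma x=y}b_{\gamma\infty},\qquad z(s):=\frac{(\lambda s-xy)(s-1)}{(s-x)(s-y)}.$$

*Proof.* Let $x\notin S$. We apply (H) to $[0,1,y,\infty]$ and then apply (W) at $\infty$.

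First take $y=\infty$. The term $s=\infty$ vanishes because $l_\lambda\subset\mathcal Oe_2$. For $s\in\mathbb F_q$, the quadruple (2.2.1) has at least three distinct entries. Its cross-ratio $x(s-1)/(s-x)$ runs through $\mathbb P^1(\mathbb F_q)\setminus\{x\}$. By (N) we get $\eta_\infty a_xh(\infty)=-h(x)$. So $h(\infty)=0$ would force $h=0$, by §2.1, §2.2 and (W). This proves (1) and (2).

Now let $y\notin S$. The cross-ratio of (2.2.1) is $z(s)$. Its numerator and denominator have no common zero, so no three entries agree. Two equal pairs occur exactly in the cases
$$s=y=x,\qquad s=1,\ y=\gamma_0x,\qquad s=0,\ y=\gamma_1x,$$
and then $z(s)$ is $\infty$, $0$, $1$ respectively.

For $s=\infty$ we get $\mathcal N$ or its split form, and $z(\infty)=\lambda$. A splitting is a function with at most a simple pole at $x$ and no other pole, taking the values $0,1,y$ at $0,1,\lambda$. It must be $(1-x)t/(t-x)$, so it exists exactly when $y=\gamma_\lambda x$. Adding the terms gives (3).

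By (1) and (3), the $\mathbb Z$-span of the $b_y$ is a ring. Hence they are algebraic integers. ∎

## 3. Review: Drinfeld modules

From now on $q=2^f$. We write $\operatorname{Tr}$ for the trace $\mathbb F_q\to\mathbb F_2$ and put $\psi(y):=(-1)^{\operatorname{Tr}y}$.

**3.1. The module $\phi$ and its adjoint.** Let $A:=\mathbb F_2[T]$ and $\tau(y):=y^2$. For a non-zero element $\Delta$ of a field of characteristic $2$, let $\phi=\phi^\Delta$ be the Drinfeld $A$-module with
$$\phi_T=\tau+\Delta\tau^2 .$$
We write $\phi[n]$ for the $n$-torsion points in an algebraic closure. Then $\phi[n]\cong(A/n)^2$ for $n$ prime to $T$, and $\phi[T^k]\cong A/T^k$. For $n$ prime to $T$, the equation $\phi_n(y)=0$ defines a finite étale cover of the line $\Delta\neq0$.

The adjoint of $u=\sum e_j\tau^j$ is the map $u^*(c):=\sum(e_jc)^{2^{-j}}$ on the perfect closure. Over $\mathbb F_q$ it satisfies $\operatorname{Tr}(c\,u(y))=\operatorname{Tr}(u^*(c)\,y)$. The maps $\phi_a^*$ define a second $A$-module structure, with
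$$\phi_T^*(c)=c^{1/2}+(\Delta c)^{1/4}.$$

**Lemma 3.1.1.** *Let $a\in A$ have degree $d$, and write $\phi_a=\sum_{i=0}^{2d}c_{a,i}\tau^i$ with $c_{a,i}\in\mathbb F_2[\Delta]$. Then $\deg c_{a,i}\leqslant(2^i-1)/3$. For $0\leqslant j\leqslant d$, the polynomial $c_{a,d+j}$ vanishes at $\Delta=0$ to order exactly $(4^j-1)/3$.*

*Proof.* Expand $(\tau+\Delta\tau^2)^e$ into words. A word with $j$ letters $\Delta\tau^2$ equals $\Delta^{2^{i_1}+\dots+2^{i_j}}\tau^{e+j}$, where the $i_k$ lie in $[0,e+j-2]$ and differ by at least $2$. This gives the degree bound. Among the words with $e\leqslant d$ and $\tau$-degree $d+j$, the least exponent of $\Delta$ occurs only for $(\Delta\tau^2)^j\tau^{d-j}$. ∎

We use the following consequence of the good reduction of Drinfeld modular curves, the Weil pairing, and the genus formula. See [Dri74], [Gek86] and [vdH06].

**Theorem 3.2.** *Let $n\in A$ be prime to $T$.*

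1. *For an indeterminate $\Delta$, the Galois group of $\phi[n]$ over $\overline{\mathbb F}_2(\Delta)$ is $G=\mathrm{SL}_2(A/n)$.*
2. *If $n$ is prime, the genus $g_n$ of the splitting field satisfies $2g_n-2=|G|\,(2/3-2^{1-\deg n})$. In particular $g_n\leqslant|G|$.*
3. *For $\Delta\in\mathbb F_q^\times$, the $q$-power map acts on $\phi[n]$ with determinant $T^f$.*

**3.3. Isogenies.** Let $\ell\ne T$ be a prime of $A$. A *line* in $\phi[\ell]$ is a submodule $C\cong A/\ell$. Put
$$u_C(y):=y\prod_{w\in C\setminus\{0\}}(1+y/w),\qquad P_C:=u_C^*(1).$$
The additive polynomial $u_C$ is an isogeny from $\phi^\Delta$ to another Drinfeld module of rank two. Comparing coefficients of $\tau$ shows that the target is $\phi^{\Delta'}$ for some $\Delta'$.

The line $C':=u_C(\phi[\ell])$ satisfies $u_{C'}u_C=\phi_\ell$, since both sides have the same kernel and linear coefficient $1$. So $(\Delta,C)\mapsto(\Delta',C')$ is an involution of the set $X_\ell(\mathbb F_q)$, where $X_\ell$ is the curve of pairs $(\Delta,C)$.

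## 4. Statement of the main result

**Theorem 4.1.** *For every $\delta>0$ there is a constant $M$ with the following property. For every $q=2^f$, all but at most $\delta q$ values of $\lambda\in\mathbb F_q\setminus\{0,1\}$ satisfy:*

1. *$[\mathbb Q(\pi):\mathbb Q]\geqslant q/M$ for every $\pi\in\mathcal A(q,\lambda)$;*
2. *$q/M\leqslant g(\lambda)\leqslant q$.*

**Theorem 4.2.** *Let $g\geqslant1$. Consider the $\lambda\in\overline{\mathbb F}_2\setminus\{0,1\}$ for which either $g(\lambda)\leqslant g$, or $[\mathbb Q(\pi):\mathbb Q]\leqslant g$ for some $q$ and some $\pi\in\mathcal A(q,\lambda)$. There are at most $8g^3$ of them, and each has degree less than $8g^2$ over $\mathbb F_2$.*

For $\lambda=\mu^2\notin\mathbb F_4$, put
$$\Delta(\lambda):=\frac{(\mu^2+\mu)^2}{(\mu^2+\mu+1)^3}.$$
The map $\lambda\mapsto\Delta(\lambda)$ is at most six-to-one. For $\Delta\in\overline{\mathbb F}_2^\times$, let $r(\Delta)$ be the $\mathbb F_2$-dimension of the $\phi^*$-submodule generated by $\phi^*_{T+1}(1)=\Delta^{1/4}$. Both theorems follow from the next three propositions.

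**Proposition 4.3.** *Let $\lambda\in\mathbb F_q\setminus\mathbb F_4$ and $\pi\in\mathcal A(q,\lambda)$. The ramification index of every prime of $\mathbb Q(\pi)$ above $2$ is divisible by $2^{r(\Delta(\lambda))}$.*

**Proposition 4.4.**

1. *Let $R\geqslant0$ be an integer. There are $2^R$ polynomials over $\mathbb F_2$, each of degree $(4^{R+1}-1)/3$, such that every $\Delta$ with $r(\Delta)\leqslant R$ is a root of one of them.*
2. *For every $\delta>0$ there is an $M$ such that, for every $q$, we have $2^{r(\Delta)}\geqslant q/M$ for all but at most $\delta q$ values of $\Delta\in\mathbb F_q^\times$.*

**Proposition 4.5.** *For every $\lambda\in\overline{\mathbb F}_2\setminus\{0,1\}$ there are a finite field $\mathbb F_{q'}\ni\lambda$ and a form $\pi\in\mathcal A(q',\lambda)$ with $[\mathbb Q(\pi):\mathbb Q]\leqslant g(\lambda)$.*

*Proof of Theorems 4.1 and 4.2.* The Drinfeld modular curve $X_0(t(t-1)(t-\lambda))$ over $\mathbb F_q(t)$ has genus $q$. Its Jacobian is semistable, has good reduction outside $S$, and has toric reduction at $\infty$ ([Dri74], [Gek86]). So $g(\lambda)\leqslant q$.

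The number $r(\Delta)$ does not depend on the choice of a finite field containing $\Delta$. By Propositions 4.3 and 4.5, both $[\mathbb Q(\pi):\mathbb Q]$ and $g(\lambda)$ are therefore at least $2^{r(\Delta(\lambda))}$ when $\lambda\notin\mathbb F_4$. For large $q$, Theorem 4.1 follows from Proposition 4.4(2) with $\delta/12$ in place of $\delta$. The remaining $q$ are covered by enlarging $M$.

For Theorem 4.2, apply Proposition 4.4(1) with $R=\lfloor\log_2g\rfloor$. Including the two values in $\mathbb F_4$, the number of $\lambda$ is at most
$$2+6\cdot2^R\cdot\frac{4^{R+1}-1}{3}\leqslant8g^3 .$$
Each has degree at most $2(4^{R+1}-1)<8g^2$. ∎

## 5. Proof of the main results

### 5.1. Hecke eigenvalues modulo 4: proof of Proposition 4.3

Embed $\mathbb Q(\pi)$ in $\overline{\mathbb Q}_2$, and normalize the valuation by $v(2)=1$. All congruences below are in the ring of integers of $\overline{\mathbb Q}_2$. Note that $q\geqslant8$.

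Put $\kappa:=\mu^2+\mu+1$ and $\Delta:=\Delta(\lambda)$. We use the coordinate
$$X=\frac{\kappa}{x+\mu},$$
and likewise $Y$ and $Z$ for $y$ and $z$. Write $b(X):=b_x$, so that $b(0)=1$. The involutions in $\Gamma$ fix $\mu$, so they act on $X$ by translations. Thus $S$ becomes a subgroup $V\subset\mathbb F_q$ of order $4$, and $b(X+X_0)=\pm b(X)$ for $X_0\in V$.

For $X\in\mathbb F_q$, put
$$\theta(X):=b(X)-1,\qquad\varepsilon(X):=\operatorname{Tr}(\Delta X^4)=\operatorname{Tr}(\phi_{T+1}X)\in\{0,1\}.$$

**Lemma 5.1.1.** *For all $X\in\mathbb F_q$ we have*
$$\theta(X)^2\equiv2\varepsilon(X)+2\,\theta(\phi_TX)\pmod4 .$$

*Proof.* Let $X,Y\in\mathbb F_q\setminus V$. The equation $z(s)=z$ in Proposition 2.3(3) reads
$$(z+\lambda)s^2+(xy+yz+zx+\lambda)s+xy(z+1)=0,$$
understood homogeneously in $s$ and in $z$. Let $n(z)$ be its number of roots in $\mathbb P^1(\mathbb F_q)$.

The middle coefficient equals $\kappa^2(X+Y+Z)/(XYZ)$. As a homogeneous linear form in $z$, it vanishes only at $Z=X+Y$. At that point $n(z)=1$, and elsewhere $n(z)\in\{0,2\}$. Hence
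$$b(X)b(Y)\equiv b(X+Y)\pmod2 .$$
This also holds if $X$ or $Y$ lies in $V$. Taking $Y=X$ gives $v(\theta(X))\geqslant1/2$. Therefore
$$\theta(X+Y)\equiv\theta(X)+\theta(Y)\pmod2\qquad(X,Y\in\mathbb F_q).\tag{5.1.2}$$

If $X\in V$, then $\phi_{T+1}X=0$, as is checked directly from $V=\{0,\kappa/\mu,\kappa/(\mu+1),\kappa/(\mu^2+\mu)\}$. In this case both sides of the asserted congruence are $0$ modulo $4$. So let $Y=X\notin V$, and put $X':=\phi_{T+1}X\neq0$.

For $z\in\mathbb F_q$ we have $n(z)=1+\psi(\rho)$, where
$$\rho=\frac{x^2(z+1)(z+\lambda)}{(x^2+\lambda)^2}.$$
Write $x=\mu+1/w$ and $z=\mu+u$, and put $\beta:=w+\mu w^2$. Then
$$\rho=\beta^2\big(u^2+(\mu+1)^2u+\mu(\mu+1)^2\big).$$
Since $\operatorname{Tr}(c^2)=\operatorname{Tr}(c)$, we obtain
$$\begin{aligned}\operatorname{Tr}\rho&=\operatorname{Tr}\big((\beta+(\mu+1)^2\beta^2)\,u\big)+\operatorname{Tr}\big(\mu(\mu+1)^2\beta^2\big)\\&=\operatorname{Tr}\big((w+\kappa w^2+(\mu^2+\mu)^2w^4)\,u\big)+\operatorname{Tr}\big((\mu^2+\mu)^2\kappa w^4\big)\\&=\operatorname{Tr}(X'/Z)+\varepsilon(X).\end{aligned}$$
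The last line uses $w=X/\kappa$ and $u=\kappa/Z$, with $X'/\infty:=0$.

Let $H:=\{Z\in\mathbb F_q^\times:\operatorname{Tr}(X'/Z)=1\}$. The sum of $b(Z)$ over $Z\in\mathbb P^1(\mathbb F_q)\setminus\{0\}$ is $-1$. So Proposition 2.3 gives
$$b(X)^2\equiv-\sum_z(n(z)-1)\,b_z=(-1)^{\varepsilon(X)}\Big(1+2\sum_{Z\in H}b(Z)\Big)\pmod4 .$$
The set $H$ has $q/2$ elements, which is an even number. In $\mathbb F_q$ we have
$$\sum_{Z\in H}Z=\sum_{i=0}^{f-1}X'^{\,2^i}\sum_{Z\in\mathbb F_q^\times}Z^{1-2^i}=X'.$$
By (5.1.2), it follows that $b(X)^2\equiv1+2\varepsilon(X)+2\theta(X')\pmod4$. Finally $\theta(X)^2=b(X)^2-1-2\theta(X)$ and $X+X'=\phi_TX$, so the lemma follows from (5.1.2). ∎

**Corollary 5.1.3.** *Suppose that $k\geqslant0$ is the least integer with $\varepsilon(\phi_T^kX)=1$. Then*
$$v(b(X)-1)=1-2^{-k-1}.$$

*Proof.* If $k=0$, then $\theta(X)^2/2$ is a unit. If $k>0$, then $v(\theta(\phi_TX))=1-2^{-k}<1$ by induction, and the lemma gives $2v(\theta(X))=2-2^{-k}$. ∎

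Put $r:=r(\Delta)\geqslant1$. We have $\varepsilon(\phi_T^kX)=\operatorname{Tr}\big(\phi_{T^k}^*(\Delta^{1/4})\,X\big)$. By the definition of $r$, these linear forms are independent for $0\leqslant k<r$. So some $X$ satisfies the hypothesis of Corollary 5.1.3 with $k=r-1$. Then $b(X)-1\in\mathbb Q(\pi)$ has valuation $1-2^{-r}$. This proves Proposition 4.3.

### 5.2. Proof of Proposition 4.4(1)

If $r(\Delta)\leqslant R$, then $\phi_a^*(1)=0$ for some multiple $a$ of $T+1$ of degree $d:=R+1$. There are $2^R$ such polynomials $a$. Now
$$\phi_a^*(1)^{4^d}=\sum_{i=0}^{2d}c_{a,i}(\Delta)^{2^{2d-i}}.$$
By Lemma 3.1.1, the last term is $\Delta^{(4^d-1)/3}$ and all other terms have smaller degree. This proves the assertion.

### 5.3. Small primes

For $\Delta\in\mathbb F_q^\times$, let $N_\Delta$ be $\mathbb F_q$ viewed as an $A$-module through $\phi^\Delta$. It is generated by two elements. Put
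$$U_\Delta:=\{y\in N_\Delta:\ \operatorname{Tr}(\phi_ay)=0\text{ for all }a\in A\}.$$
This submodule is the orthogonal complement of the $\phi^*$-submodule generated by $1$. Hence
$$2^{r(\Delta)}\geqslant\frac{q}{2\,|U_\Delta|},\tag{5.3.1}$$
and we must bound $|U_\Delta|$. We use Weil's bound in the following form: a geometrically irreducible affine plane curve of degree $D$ has $q+O(D^2\sqrt q)$ points over $\mathbb F_q$, with an absolute implied constant.

Let $Y(n)$ be the curve of pairs $(\Delta,y)$, with $\Delta\ne0$, such that $y$ has annihilator $(n)$. For $n$ prime to $T$, it is geometrically irreducible by Theorem 3.2(1).

The curve $Y(T^k)$ is also geometrically irreducible. Its equation $1+\Delta\,\phi_{T^{k-1}}(y)^2=0$ has degree $2^{2k-1}$ in $y$. At the place where $\Delta$ has valuation $-1$, the Newton polygon of $\phi_T$ shows that the valuation $v_k$ of a root satisfies $v_1=1/2$ and $v_k=(v_{k-1}+1)/4$. So $v_k$ has denominator exactly $2^{2k-1}$.

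**Lemma 5.3.2.** *Fix a prime $m\in A$ and $k\geqslant1$. The number of $\Delta\in\mathbb F_q^\times$ such that $N_\Delta$ contains a copy of $A/m^k$ is at most $2^{1-k}q+o(q)$.*

*Proof.* Each such $\Delta$ lies under at least $|(A/m^k)^\times|\geqslant2^{k-1}$ points of $Y(m^k)(\mathbb F_q)$. ∎

We next describe the torsion points near $\Delta=0$. Let $\operatorname{ord}$ be the valuation on an algebraic closure of $\overline{\mathbb F}_2(\!(\Delta)\!)$ with $\operatorname{ord}\Delta=1$. Let $m\neq T$ be a prime of degree $d$. By Lemma 3.1.1, the Newton polygon of $\phi_m(y)$ has vertices $(1,0)$ and $(2^{d+j},(4^j-1)/3)$ for $0\leqslant j\leqslant d$. Therefore:

**(5.3.3)** *The integral points of $\phi[m]$ form a line $C_0$. For $1\leqslant j\leqslant d$, there are exactly $2^{d+j-1}$ points of valuation $-2^{j-1-d}$.*

**Lemma 5.3.4.** *Let $m\ne T$ be a prime of degree $d$. The number of $\Delta\in\mathbb F_q^\times$ with $U_\Delta[m]\ne0$ is at most*
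$$\frac q{2^d(2^d-1)}+O(8^d\sqrt q),$$
*with an absolute implied constant.*

*Proof.* The segment $j=1$ of the Newton polygon has length $2^d$ and height $1$. It gives a place of $Y(m)_{\overline{\mathbb F}_2}$ at which $y$ has a simple pole. So the double cover $w^2+w=y$ of $Y(m)$ is geometrically irreducible.

Both curves are obtained from plane curves of degree $O(4^d)$ by removing the points with $\Delta=0$. So both have $q+O(16^d\sqrt q)$ points, and
$$\sum_{Y(m)(\mathbb F_q)}\psi(y)=O(16^d\sqrt q).$$
Each non-zero $a\in A/m$ permutes $Y(m)(\mathbb F_q)$. Hence the number of points with $y\in U_\Delta$ is
$$2^{-d}\sum_{a\in A/m}\ \sum_{Y(m)(\mathbb F_q)}\psi(\phi_ay)=2^{-d}q+O(16^d\sqrt q).$$
Each $\Delta$ in question lies under at least $2^d-1$ of these points. ∎

### 5.4. Large primes: proof of Proposition 4.4(2)

Call a prime of $A$ *large* if its degree exceeds $f/10$. Let $\mathcal B$ be the set of $\Delta\in\mathbb F_q^\times$ such that $U_\Delta[m]\neq0$ for some large prime $m$. The main step is the following estimate.

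**Proposition 5.4.1.** *We have $|\mathcal B|=o(q)$ as $q\to\infty$.*

We first prove three lemmas.

**Lemma 5.4.2.** *Only $o(q)$ values of $\Delta\in\mathbb F_q^\times$ satisfy $\phi[m]\subset\mathbb F_q$ for some large prime $m$.*

*Proof.* We may assume $f\geqslant10$, so that $m\ne T$. By Theorem 3.2(3), $m$ divides $T^f+1$. This leaves fewer than $10$ primes.

Fix one of them. Each $\Delta$ in question is a place which splits completely in the splitting field of $\phi[m]$ over the rational function field over $\mathbb F_q$. If such a place exists, the splitting field has constant field $\mathbb F_q$ and Galois group $G=\mathrm{SL}_2(A/m)$. By Theorem 3.2(2) and Weil's bound, the number of such places is at most $(q+1)/|G|+2\sqrt q$. Since $|G|>q^{1/10}$, the lemma follows. ∎

**Lemma 5.4.3.** *Let $\Delta$ be an indeterminate. Let $\ell_1,\dots,\ell_n$ be distinct primes other than $T$ and $T+1$, and let $C_i\subset\phi[\ell_i]$ be lines. Then $P_{C_1},\dots,P_{C_n}$ are $A$-linearly independent for the action $\phi^*$.*

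*Proof.* Suppose that $\sum\phi^*_{a_i}(P_{C_i})=0$ with $a_1\ne0$. By Theorem 3.2(1), the Galois group can move $C_1$ to any line of $\phi[\ell_1]$ while fixing the other $C_i$. So $\phi_{a_1}^*$ kills $P_C+P_{C_0}$, where $C_0\subset\phi[\ell_1]$ is the line in (5.3.3) and $C$ is any other line. We show that this is impossible. Put $d:=\deg\ell_1$.

We have $\phi[\ell_1]=C_0\oplus C$. By (5.3.3), $C$ has $2^{j-1}$ points of valuation $-2^{j-1-d}$ for $1\leqslant j\leqslant d$. If $u_C=\sum e_j\tau^j$, it follows that $e_0=1$ and $\operatorname{ord}e_j=2^{-d}(4^j-1)/3$. The numbers $2^{-j}\operatorname{ord}e_j$ increase strictly with $j$. Hence
$$\operatorname{ord}(P_C-1)=2^{-d-1}.$$

The polynomial $u_{C_0}$ has coefficients in $\overline{\mathbb F}_2[[\Delta]]$ and reduces to $\ell_1(\tau)$ modulo $\Delta$. Since $\ell_1(1)=1$, we get $\operatorname{ord}(P_{C_0}-1)\geqslant2^{-d}$. So $c:=P_C+P_{C_0}$ has valuation $2^{-d-1}$.

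The map $\phi_T^*$ halves any valuation lying strictly between $0$ and $1$. Thus the elements $\phi^*_{T^k}(c)$ have distinct finite valuations, and $\phi^*_{a_1}(c)\ne0$. ∎

**Lemma 5.4.4.** *Fix distinct primes $\ell_1,\dots,\ell_{20}$ other than $T$ and $T+1$. Let $X$ be the curve of tuples $(\Delta,C_1,\dots,C_{20})$, where $C_i$ is a line in $\phi[\ell_i]$. At only $o(q)$ points of $X(\mathbb F_q)$ do the $P_{C_i}$ lie in a $\phi^*$-submodule of $\mathbb F_q$ of order at most $q^{9/10}$.*

*Proof.* Put $k:=\lfloor9f/200\rfloor+1$, so that $2^{20k}>q^{9/10}$. At each point in question, the pigeonhole principle gives $a_1,\dots,a_{20}\in A$, of degree less than $k$ and not all zero, such that $\Phi:=\sum\phi^*_{a_i}(P_{C_i})$ vanishes.

Let $d:=\max\deg\ell_i$. Each $P_{C_i}^{2^d}$ is a regular function on $X$, independent of $q$, and
$$\Phi^{2^{2k+d}}=\sum_i\sum_{j\leqslant2k}\Big(c_{a_i,j}^{2^d}\,P_{C_i}^{2^d}\Big)^{2^{2k-j}}.$$
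The curve $X$ is geometrically irreducible by Theorem 3.2(1), and this regular function is non-zero by Lemma 5.4.3. By Lemma 3.1.1, it has poles of order $O(4^k)$ at the finitely many points at infinity. So it has $O(4^k)$ zeros. Summing over the $a_i$ gives $O(2^{22k})=O(q^{99/100})$ points. ∎

*Proof of Proposition 5.4.1.* Fix a set $\Lambda$ of $L$ primes other than $T$ and $T+1$. We take $q$ so large that none of them is large. Let $\nu_\ell(\Delta)$ be the number of points of $X_\ell(\mathbb F_q)$ above $\Delta$, and put $\nu:=\sum_{\ell\in\Lambda}\nu_\ell$.

The group $\mathrm{SL}_2(A/\ell)$ is doubly transitive on lines. By Theorem 3.2(1) and Weil's bound, the averages over $\Delta\in\mathbb F_q^\times$ of
$$\nu_\ell,\qquad\nu_\ell^2,\qquad\nu_\ell\nu_{\ell'}\quad(\ell\ne\ell')$$
tend to $1$, $2$ and $1$. So the mean and the variance of $\nu$ both tend to $L$. By Chebyshev's inequality, $\nu(\Delta)\geqslant L/2$ outside a set of size $4q/L+o(q)$.

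Call $(\Delta,C)\in X_\ell(\mathbb F_q)$, with $\ell\in\Lambda$, *marked* if the target $\Delta'$ of $u_C$ lies in $\mathcal B$. By the involution of §3.3, the number $W$ of marked pairs satisfies
$$W=\sum_{\Delta'\in\mathcal B}\nu(\Delta')\geqslant\frac L2\Big(|\mathcal B|-\frac{4q}L\Big)-o(q).\tag{5.4.5}$$

We now bound $W$ from above. Let $(\Delta,C)$ be marked, with $\Delta$ outside the exceptional set of Lemma 5.4.2. Choose a large prime $m$ with $U_{\Delta'}[m]\ne0$. Since $m\neq\ell$, the isogeny $u_C$ induces an isomorphism $N_\Delta[m]\to N_{\Delta'}[m]$. By the choice of $\Delta$, these modules are isomorphic to $A/m$. So $N_{\Delta'}[m]\subset U_{\Delta'}$, and
$$\operatorname{Tr}(P_C\,y)=\operatorname{Tr}(u_C(y))=0\qquad\text{for all }y\in N_\Delta[m].$$
Thus $P_C$ lies in the $\phi^*$-submodule $N_\Delta[m]^\perp$, whose order is less than $q^{9/10}$.

For a given $\Delta$, fewer than $10$ large primes satisfy $N_\Delta[m]\ne0$. So if marked pairs occur above $\Delta$ for $200$ different $\ell\in\Lambda$, then $20$ of them share the same $m$. By Lemma 5.4.4, this happens for only $o(q)$ values of $\Delta$. Since $\nu$ is bounded in terms of $\Lambda$, all the exceptional values together contribute $o(q)$ to $W$.

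Above any other $\Delta$ there are at most $\big(200\sum_\ell\nu_\ell(\Delta)^2\big)^{1/2}$ marked pairs, by the Cauchy–Schwarz inequality. A second application of that inequality gives
$$W\leqslant20\sqrt L\,q+o(q).$$
Together with (5.4.5), this yields $\limsup|\mathcal B|/q\leqslant40/\sqrt L+4/L$. As $L$ is arbitrary, the proposition follows. ∎

*Proof of Proposition 4.4(2).* Fix $d_0\geqslant1$. There are at most $2^d$ primes of degree $d$. By Lemma 5.3.4, the number of $\Delta$ with $U_\Delta[m]\neq0$ for some prime $m$ of degree in $(d_0,f/10]$ is at most
$$\sum_{d_0<d\leqslant f/10}\Big(\frac q{2^d-1}+O(16^d\sqrt q)\Big)\leqslant2^{1-d_0}q+O(q^{9/10}).$$
Choose $d_0$ with $2^{1-d_0}<\delta/3$. Let $n$ be the product of the primes of degree at most $d_0$, and choose $k$ with $2^{1-k}\deg n<\delta/3$.

By Lemma 5.3.2 and Proposition 5.4.1, for large $q$ the module $U_\Delta$ is killed by $n^k$ for all but $\delta q$ values of $\Delta$. For these values $|U_\Delta|\leqslant4^{k\deg n}$, and (5.3.1) gives the assertion. The remaining $q$ are covered by enlarging $M$. ∎

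### 5.5. Abelian varieties: proof of Proposition 4.5

The following lemma is familiar from the theory of double affine Hecke algebras (*cf.* [Obl04]).

**Lemma 5.5.1.** *Let $g_1,\dots,g_4$ act irreducibly on a finite-dimensional vector space over an algebraically closed field. Suppose that $g_1g_2g_3g_4=1$, that $(g_i-1)^2=0$ for all $i$, and that some $g_i\neq1$. Then the space has dimension $2$, and every $g_i\ne1$.*

*Proof.* Put $n_i:=g_i-1$. The element
$$g_1g_2+(g_1g_2)^{-1}=2+n_1n_2+n_2n_1$$
commutes with $g_1$ and $g_2$. It equals $g_3g_4+(g_3g_4)^{-1}$, so it also commutes with $g_3$ and $g_4$. Hence it is a scalar.

The same argument applies to the relations $g_2g_3g_4g_1=1$ and $g_1g_3(g_3^{-1}g_2g_3)g_4=1$. So $n_in_j+n_jn_i$ is a scalar for all $i,j\leqslant3$. The algebra generated by the $g_i$ therefore has dimension at most $8$. By Burnside's theorem the space has dimension at most $2$, and dimension $1$ is excluded by the hypotheses.

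If some $g_i=1$, we may rotate the relation so that $g_4=1$. Then $\operatorname{tr}(n_1n_2)=0$, so $n_1$ and $n_2$ are linearly dependent. This contradicts irreducibility. ∎

Let $J$ be an abelian variety of dimension $g(\lambda)$ as in the definition of $g(\lambda)$. It is defined over some $\mathbb F_{q'}(t)$, with $\lambda\in\mathbb F_{q'}$. Let $\mathbb V$ be the local system $H^1(J,\overline{\mathbb Q}_3)$ on $\mathbb P^1\setminus S$.

The system $\mathbb V$ is geometrically semisimple [Del80, 3.4.1]. Every inertia element $g$ satisfies $(g-1)^2=0$ on $\mathbb V$, and some inertia element acts non-trivially [SGA7, Exp. IX]. In particular $\mathbb V$ is tame. The geometric tame fundamental group is topologically generated by four inertia generators with product $1$. By Lemma 5.5.1, $\mathbb V$ has a geometric constituent of rank $2$ with non-trivial unipotent monodromy at all four points.

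After enlarging $q'$, this constituent extends to a subsystem of $\mathbb V$ over $\mathbb F_{q'}$. Its determinant is geometrically trivial. Fix an isomorphism $\overline{\mathbb Q}_3\cong\mathbb C$. By the Langlands correspondence and its local–global compatibility [Laf02], the subsystem corresponds to $\pi\otimes\alpha^{\deg}$ for some $\pi\in\mathcal A(q',\lambda)$ and $\alpha\in\mathbb C^\times$.

The group $\operatorname{Aut}(\mathbb C)$ acts on irreducible local systems through their Frobenius polynomials, again by [Laf02]. The Frobenius polynomials of $\mathbb V$ have rational coefficients. So, by the Chebotarev theorem, $\operatorname{Aut}(\mathbb C)$ permutes the constituents of $\mathbb V$. Hence every Galois conjugate of $\pi$ has a twist by some $\alpha'^{\deg}$ among these constituents.

Distinct conjugates give distinct constituents. Indeed, all of them are Steinberg at $\infty$, and the Steinberg representation is not isomorphic to a non-trivial twist of itself. Therefore
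$$2\,[\mathbb Q(\pi):\mathbb Q]\leqslant\operatorname{rank}\mathbb V=2g(\lambda).$$
This proves Proposition 4.5, and completes the proofs of Theorems 4.1 and 4.2.
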